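\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\DeclareMathOperator{\perm}{Sym}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\frat}{Frat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Nielsen equivalence and Sylow subgroups]{Nielsen equivalence with one extra generator\\ and the Sylow subgroups of a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

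\begin{abstract}
Let $G$ be a finite group whose Sylow subgroups can all be generated by $d\ge2$ elements. We prove that the product replacement graph $\Gamma_k(G)$ is connected for every $k>d(G)$, as conjectured by Pak, provided that $k\ge C(\log d)^5$. Consequently, once $d$ exceeds an absolute constant, Nielsen moves reduce every generating tuple of $G$ to $d+1$ elements. The bound $d+1$ is sharp, and it is the one that Guralnick and Lucchini obtained for $d(G)$.
\end{abstract}

\maketitle

\section{Introduction}

A generating tuple of a finite group $G$ is independent if none of its entries can be omitted. The smallest and the largest length of such a tuple are denoted by $d(G)$ and $m(G)$. Put $d_p(G)=d(P)$, where $P$ is a Sylow $p$-subgroup of $G$. Guralnick \cite{Gu} and Lucchini \cite{Lu} proved that $d(G)\le 1+\max_pd_p(G)$. Lucchini, Moscatiello and Spiga \cite{LMS} asked for a counterpart of this theorem for $m(G)$. They conjectured a polynomial bound in terms of $\delta(G)=\sum_pd_p(G)$, and Harper \cite{Ha} proved that $m(G)\le10^{10}\delta(G)^{10}$. The sum cannot be replaced by a maximum, since $m(G)$ is unbounded on cyclic groups.

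A major reason for studying $m(G)$ is its role in the product replacement algorithm \cite{DS,Pak}. There one may modify a tuple before omitting an entry. A \emph{Nielsen move} permutes the entries, inverts one of them, or multiplies one of them on either side by another. Following \cite{CV}, let $\mu(G)$ be the largest length of a generating tuple that stays independent under every sequence of Nielsen moves. Thus $d(G)\le\mu(G)\le m(G)$, and cyclic groups are no longer an obstruction.
\begin{center}
{\em Does the bound of Guralnick and Lucchini hold for $\mu(G)$?}
\end{center}

The question is tied to a well-known problem. The product replacement graph $\Gamma_k(G)$ has the generating $k$-tuples of $G$ as vertices, and its edges are given by the moves $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$. For $k>d(G)$, it is connected if and only if all generating $k$-tuples are equivalent under Nielsen moves \cite[Proposition 2.2.1]{Pak}.

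\begin{con}[Pak \cite{Pak}]\label{pak}
If $G$ is a finite group and $k>d(G)$, then $\Gamma_k(G)$ is connected.
\end{con}

For simple groups this is a form of Wiegold's conjecture. Dunwoody \cite{Du} proved Conjecture~\ref{pak} for soluble groups. Gilman \cite{Gi}, Evans \cite{Ev} and Garion \cite{Ga} dealt with families of simple groups of rank one. Avni and Garion \cite{AG} proved connectivity for simple groups of Lie type of rank $r$ when $k$ exceeds a function of $r$. For an arbitrary finite group, $\Gamma_k(G)$ is connected if $k\ge d(G)+m(G)$ or $k>\log_2|G|$; see the survey \cite{Lub}.

Our main result reaches the conjectured threshold $d(G)+1$ for all finite groups, subject only to a polylogarithmic lower bound on $k$. Logarithms are to base $2$ throughout.

\begin{thm}\label{main}
There is a constant $C$ with the following property. Let $d\ge2$ and let $G$ be a finite group with $d_p(G)\le d$ for every prime $p$. If $k>d(G)$ and $k\ge C(\log d)^5$, then $\Gamma_k(G)$ is connected. In particular,
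$$\mu(G)\le\max\{d(G),\,C(\log d)^5\}.$$
\end{thm}

So Conjecture~\ref{pak} holds in full for every group with $d(G)\ge C(\log d)^5$. The theorem also answers the question above for all but finitely many $d$.

\begin{cor}\label{coro}
There is a constant $d_0$ with the following property. If $d\ge d_0$ and every Sylow subgroup of the finite group $G$ can be generated by $d$ elements, then $\mu(G)\le d+1$, and $\Gamma_k(G)$ is connected for every $k\ge d+2$.
\end{cor}

The bound $d+1$ is attained by $C_3^d\rtimes C_2$, where $C_2$ acts by inversion.

The lower bound on $k$ can also be read from the chief factors. For a non-abelian simple group $S$, let $R(S)$ be the least degree of a non-trivial projective representation of $S$ over one of the fields $\overline{\F}_p$. Then $R(\alt(n))<n$, and $R(S)=O(r)$ if $S$ is of Lie type of rank $r$.

\begin{thm}\label{chief}
There is a constant $C$ with the following property. Let $G$ be a finite group and let $k>d(G)$. If $k\ge C\big(\log(t\,R(S))\big)^4$ for every non-abelian chief factor $S^t$ of $G$, then $\Gamma_k(G)$ is connected.
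\end{thm}

This condition involves neither the number of chief factors nor the fields over which they are defined. For soluble groups it is empty, and we recover Dunwoody's theorem. For simple groups of Lie type it shows that the function of Avni and Garion can be taken polylogarithmic in the rank. Conjecture~\ref{pak} is not settled here for the remaining small values of $k$. We use the classification of the finite simple groups, and we have not computed the constants.

One device is used repeatedly. Among all tuples equivalent to a given one, we choose one whose first $j$ entries maximise a numerical invariant. If the invariant is not yet as large as desired, one more entry increases it. We then multiply $j$ unused entries by suitable elements of the subgroup generated by those $j+1$, and show that these $j$ entries alone attain the larger value. This contradicts the choice of the tuple.

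Section~\ref{aux} sets up this method. It is applied to linear groups in Section~\ref{linear} and to simple groups in Section~\ref{simple}. Section~\ref{sylow} exploits the hypothesis on Sylow subgroups, building on ideas from \cite{LMS}. The three results above are proved in Section~\ref{proofs}. All implied constants are absolute.

\section{Auxiliary results on Nielsen moves}\label{aux}

\begin{defn}
A \emph{system} $(G,H,\mathbf x)$ consists of a finite group $G$, a subgroup $H$ and a tuple $\mathbf x=(x_1,\dots,x_m)$ with $G=\langle H,x_1,\dots,x_m\rangle$. An \emph{$H$-move} permutes the entries, or replaces some $x_i$ by $ux_iv$ with $u,v\in\langle H,x_l: l\ne i\rangle$. A \emph{$j$-factor} is a subgroup $K=\langle H,y_1,\dots,y_i\rangle$, where $i\le j$ and $(y_1,\dots,y_m)$ is obtained from $\mathbf x$ by $H$-moves.
\end{defn}

In particular $G$ is a $j$-factor when $m\le j$. A factor $K$ always comes with the entries that define it, so it gives two new systems, $(K,H,(y_1,\dots,y_i))$ and $(G,K,(y_{i+1},\dots,y_m))$. A $j$-factor of the first is a $j$-factor of the original system. A $j$-factor of the second is called a \emph{$j$-factor over $K$}; it is an $(i+j)$-factor of the original system.

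Until the end of Section~\ref{simple}, every system is equipped with a subgroup $Y$ such that $G=HY$. For $H\le K\le G$ we write $K_Y=K\cap Y$, so that $K=HK_Y$. The two systems above are equipped with $K_Y$ and $Y$ respectively. Any entry can be brought into $Y$ by an $H$-move. This gives the following observation.

\begin{lemma}\label{twist}
Let $K$ be an $i$-factor and suppose that $m\ge i+j$. There exist $y_1,\dots,y_j\in Y$ such that $\langle H,y_1w_1,\dots,y_jw_j\rangle$ is a $j$-factor for all $w_1,\dots,w_j\in K$.
\end{lemma}

The next lemma, and its use for merging orbits in Lemma~\ref{nu}, adapt the random subproduct method of \cite{BC}.

\begin{lemma}\label{escape}
Let $Y_1,\dots,Y_s$ be proper subgroups of $Y$ containing $H_Y$. There is a $1$-factor $K$ such that $K_Y\not\le Y_a$ for at least half of the indices $a$. In particular, $Y$ is generated by the subgroups $K_Y$, where $K$ runs over the $1$-factors.
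\end{lemma}
\begin{proof}
Let $G_a=\{g\in G:Y_aHg=Y_aH\}$. This subgroup contains $H$, and it is proper because $Y_aH\cap Y=Y_a$. If $K\ge H$ and $K_Y\le Y_a$, then $Y_aH=Y_aK$, so $K\le G_a$.

Let $z=x_1^{\epsilon_1}\cdots x_m^{\epsilon_m}$, with the $\epsilon_i\in\{0,1\}$ independent and uniform. Let $i$ be the last index with $x_i\notin G_a$. Whatever the other exponents are, at most one value of $\epsilon_i$ gives $z\in G_a$. Hence some $z$ lies outside at least half of the $G_a$. Take $K=\langle H,z\rangle$.
\end{proof}

\begin{lemma}\label{divisor}
Let $e_0$ be a positive integer. Let $(Y_e)_{e\mid e_0}$ be subgroups with $Y_{e_0}=Y$ and $Y_e\cap Y_{e'}=Y_{\gcd(e,e')}$. For a factor $K$, let $e(K)$ be the least $e$ with $K_Y\le Y_e$. Suppose that every factor $K$ satisfies
$$\sum_{l\mid e(K),\ l\text{ prime}}|K_Y:K_Y\cap Y_{e(K)/l}|^{-2}<1.$$
Then $e(K)=e(G)$ for some $4$-factor $K$.
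\end{lemma}
\begin{proof}
We may assume that $m\ge5$. Choose a $2$-factor $K$ with $e(K)$ maximal, and suppose that $e(K)\ne e(G)$. By Lemma~\ref{escape}, some $1$-factor $K'$ over $K$ has $e':=e(K')>e(K)$. For each prime $l\mid e'$, let $e_l$ be the largest divisor of $e_0$ whose $l$-part is smaller than that of $e'$. Then $K'_Y\cap Y_{e_l}=K'_Y\cap Y_{e'/l}$.

Take $y_1,y_2$ as in Lemma~\ref{twist} for $K'$, and let $w_1,w_2\in K'_Y$ be independent and uniform. Both $y_1w_1$ and $y_2w_2$ lie in $Y_{e_l}$ with probability at most $|K'_Y:K'_Y\cap Y_{e'/l}|^{-2}$. So for some choice this happens for no $l$. Then $e'$ divides $e(\langle H,y_1w_1,y_2w_2\rangle)$, contrary to the choice of $K$.
\end{proof}

\begin{defn}
For a finite group $M$, let $\nu(M)$ be the least $j$ with the following property: for every system, every $Y$ as above and every epimorphism $\pi:Y\to M$, some $j$-factor $K$ satisfies $\pi(K_Y)=M$.
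\end{defn}

\begin{lemma}\label{nu}
Let $M$ be a finite group.
\begin{enumerate}[\rm(a)]
\item $d(M)\le\nu(M)\le\log|M|$.
\item If $M_1\trianglelefteq M$, then $\nu(M)\le\nu(M_1)+\nu(M/M_1)$.
\item If $M$ is cyclic, then $\nu(M)\le4$.
\item $\nu(\alt(n))\le15\log n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For the lower bound take $H=1$ and $G=Y=M$. For the upper bound, Lemma~\ref{escape} shows that one more entry enlarges $\pi(K_Y)$ as long as it is proper.

(b) Choose a $\nu(M/M_1)$-factor $K$ with $\pi(K_Y)M_1=M$. Then $G=K\pi^{-1}(M_1)$, and we apply the definition of $\nu(M_1)$ over $K$.

(c) Apply Lemma~\ref{divisor}, with $Y_e$ the preimage of the subgroup of order $e$. Its hypothesis holds since $\sum_{l\text{ prime}}l^{-2}<1$.

(d) By (a) we may assume that $n\ge8$. Let $Y$ act on the ordered $6$-tuples of distinct points. Suppose that $K_Y$ has $s\ge2$ orbits, and apply Lemma~\ref{escape} over $K$ to their setwise stabilisers. At least half of the orbits merge with others, so at most $3s/4$ remain. Transitivity is therefore reached after at most $\log n^6/\log(4/3)\le15\log n$ steps. By the classification, $\alt(n)$ has no proper $6$-transitive subgroup \cite[Chapter 7]{DM}.
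\end{proof}

\section{A result on linear groups}\label{linear}

Let $\F=\overline{\F}_p$, let $n\ge2$ and put $\lambda=\lceil\log n\rceil$. In this section $V$ is a left $\F Y$-module of dimension at most $n$. For $H\le K\le G$, let $A(K)$ be the span of the image of $K_Y$ in $\End(V)$, let $J(K)$ be its radical, and put $\sigma(K)=\dim A(K)/J(K)$.

If $K\le K'$, then $A(K)\cap J(K')\subseteq J(K)$. Hence $\sigma(K)\le\sigma(K')$, and
\begin{equation}\label{equal}
\sigma(K)=\sigma(K')\ \Longrightarrow\ A(K')=A(K)+J(K')\ \text{ and }\ J(K)=A(K)\cap J(K').
\end{equation}

\begin{thm}\label{span}
If $V$ has composition length $\ell$, then $A(K)=A(G)$ for some $(O(\lambda^4)+\ell^2)$-factor $K$.
\end{thm}

The proof does not use the classification. Lemmas~\ref{spread}--\ref{half} deal with irreducible modules, and Lemmas~\ref{merge}--\ref{plateau} with the radical.

For subspaces $U,U'$ of a vector space, put $\partial(U,U')=2\dim(U+U')-\dim U-\dim U'$. The first lemma is an averaged form of the principle that an almost invariant subspace is close to an invariant one (compare \cite{Wa}).

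\begin{lemma}\label{spread}
Let $W$ be a finite-dimensional module for a finite group $L$, and let $U$ be a subspace. There is a submodule $U_0$ such that $\Ex_{w\in L}\,\partial(U',wU)\ge\partial(U_0,U)$ for every subspace $U'$.
\end{lemma}
\begin{proof}
The function $\varphi(U')=\Ex_w\,\partial(U',wU)$ is $L$-invariant and satisfies
$$\varphi(U_1+U_2)+\varphi(U_1\cap U_2)\le\varphi(U_1)+\varphi(U_2).$$
So the subspaces minimising $\varphi$ are closed under sums. The largest of them, $U_0$, is $L$-invariant, and therefore $\varphi(U_0)=\partial(U_0,U)$.
\end{proof}

\begin{lemma}\label{cosets}
Let $L\le Y$ be irreducible on $V$, let $y_1,\dots,y_{2j}\in Y$, and let $w_1,\dots,w_{2j}\in L$ be independent and uniform. Then $\langle y_1w_1,\dots,y_{2j}w_{2j}\rangle$ is reducible with probability at most $n^4(3/4)^j$.
\end{lemma}
\begin{proof}
We may assume that $\dim V=n$. Reveal the $w_i$ two at a time. Let $B$ be the unital algebra generated so far. Put $a=\dim B$, $b=\min(a,n^2-a)$ and $\psi(a)=(n^2-a)/a$, and suppose that $b>0$. If $yw$ and $y'w'$ are the next two elements, the dimension grows by at least
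$$\Delta=\dim(B+ywBy'w')-a=\tfrac12\,\partial(y^{-1}B,\,wBy'w').$$
Since $L\times L$ is irreducible on $\End(V)$, Lemma~\ref{spread} gives $\Ex\Delta\ge b/2$. As $0\le\Delta\le b$, we have
$$\psi(a+\Delta)\le\frac{\psi(a)}{1+\Delta/b}\le\psi(a)\Big(1-\frac{\Delta}{2b}\Big).$$
Hence the final value of $\psi$ has expectation at most $n^2(3/4)^j$. If the group is reducible, this value is at least $n^{-2}$. Now use Markov's inequality.
\end{proof}

\begin{lemma}\label{half}
Suppose that $V$ is irreducible and that $H_Y$ has a composition factor $Z$ on $V$ with $\dim Z>\frac12\dim V$. Then $K_Y$ is irreducible for some $4\lambda$-factor $K$.
\end{lemma}
\begin{proof}
Since $Z$ has multiplicity one, there is a smallest $H_Y$-submodule $U$ involving $Z$. We claim that $A(K)U=V$ for some $2\lambda$-factor $K$.

We may assume that $m>2\lambda$. Choose a $\lambda$-factor $K$ with $\dim A(K)U$ maximal, and suppose that $A(K)U\ne V$. By Lemma~\ref{escape} there is a $1$-factor $K'$ over $K$ for which $W=A(K')U$ is larger. Let $U_0$ be the $K'_Y$-submodule of $V$ given by Lemma~\ref{spread}. If $U\subseteq U_0$, then $W\subseteq U_0$. Otherwise $U/(U\cap U_0)$ involves $Z$, so its dimension exceeds $\frac12\dim V$. In both cases
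$$\partial(U_0,U)=2\dim U/(U\cap U_0)+\dim U_0-\dim U\ge\dim W-\dim U.$$
Apply Lemma~\ref{spread} to $y^{-1}U'$. It follows that, for every subspace $U'$ and every $y\in Y$, some $w\in K'_Y$ satisfies
$$\dim(U'+ywU)\ge\tfrac12(\dim U'+\dim W).$$
Take $y_1,\dots,y_\lambda$ as in Lemma~\ref{twist} for $K'$. Choosing $w_1,\dots,w_\lambda$ in turn, we obtain $\dim(U+\sum_iy_iw_iU)\ge\dim W$. This contradicts the choice of $K$ and proves the claim.

For the factor $K$ in the claim, no proper $K_Y$-submodule involves $Z$. Let $Z'$ be the composition factor of $K_Y$ that involves $Z$. Apply the claim over $K$ to $V^*$. We obtain a $4\lambda$-factor $K''$ such that no proper $K''_Y$-submodule of $V^*$ involves $(Z')^*$. If $V_0$ were a non-zero proper $K''_Y$-submodule of $V$, then neither $V_0$ nor $V/V_0$ would involve $Z'$, which is impossible.
\end{proof}

The following lemma uses Nisan's rank argument \cite{Ni}, together with the recursive merging of variables that appears in identity testing for algebraic branching programs \cite{FS,FSS}.

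\begin{lemma}\label{merge}
Let $L_1,\dots,L_s:\F^e\to\Mat_D(\F)$ and $\phi:\Mat_D(\F)\to\F$ be linear maps. Suppose that the multilinear form $\phi(L_1(\xi_1)\cdots L_s(\xi_s))$ is non-zero. Then it is non-zero at a tuple of vectors of $\F_p^e$ with at most $(1+2\lceil\log s\rceil\log D)(1+\log s)$ distinct entries.
\end{lemma}
\begin{proof}
We first show, by induction on $s$, that the vector variables $\xi_i$ can be identified with one another so that the polynomial stays non-zero and at most $1+2\lceil\log s\rceil\log D$ of them remain. This is clear for $s=1$.

For $s>1$, cut the product into two parts of length at most $\lceil s/2\rceil$. Apply induction to the first part, with the second fixed at suitable values, and then to the second part, with the first fixed at suitable values. We obtain a non-zero polynomial
$$F(\alpha,\beta)=\phi\big(B(\alpha_1,\dots,\alpha_j)\,B'(\beta_1,\dots,\beta_j)\big),\qquad j\le1+2(\lceil\log s\rceil-1)\log D.$$
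Choose $I\subseteq\{1,\dots,j\}$ minimal such that $F$ stays non-zero on setting $\beta_i=\alpha_i$ for all $i\notin I$. For $X\subseteq I$, let $\gamma^X$ be the tuple whose $i$th entry is $\beta_i$ if $i\in X$ and $\alpha_i$ otherwise. Consider the matrix
$$\big(F(\gamma^X,\gamma^{I\setminus X'})\big)_{X,X'\subseteq I}$$
over the field of rational functions. If $X\ne X'$, the two arguments agree outside $I$ and at some index of $I$, so the entry is zero by minimality. The diagonal entries are obtained from a non-zero polynomial by renaming variables. So the rank is $2^{|I|}$. The shape of $F$ shows that the rank is at most $D^2$. Thus $j+|I|\le j+2\log D$ variables suffice, which completes the induction.

The resulting polynomial has degree $s$. Hence it is non-zero at a point with coordinates in $\F_{p^u}$, where $u=1+\lfloor\log s\rfloor$. Write each vector of this point as a linear combination of $u$ vectors of $\F_p^e$, and expand by multilinearity.
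\end{proof}

\begin{lemma}\label{pgroup}
Let $P$ be a finite $p$-group and let $\rho:P\to\GL_D(\F)$ be a representation, where $D\ge2$. Let $h\le D$ and let
$$f(g_1,\dots,g_h)=\phi\big(B_0\rho(g_1)B_1\cdots\rho(g_h)B_h\big),$$
with fixed matrices $B_i$ and a linear form $\phi$. If $f$ is non-zero on $P^h$, then it is non-zero on $P_0^h$ for some subgroup $P_0$ with $d(P_0)=O(\log^3D)$.
\end{lemma}
\begin{proof}
Extend $f$ multilinearly to $\F P$. The augmentation ideal $I$ satisfies $\rho(I^D)=0$. Choose $s_1,\dots,s_h\ge0$ with $f(I^{s_1},\dots,I^{s_h})\ne0$ and with $s=\sum s_i$ maximal. Then $s<D^2$. If $s=0$, take $P_0=1$.

Otherwise substitute for the $i$th argument a product of $s_i$ terms of the form $u-1$, with a separate variable $u\in P$ for each term. An empty product is $1$. This gives a non-zero function $F(u_1,\dots,u_s)$ on $P^s$. Since $uu'-1\equiv(u-1)+(u'-1)\pmod{I^2}$ and $s$ is maximal, $F$ is a homomorphism to $(\F,+)$ in each variable.

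Let $z_1,\dots,z_e$ generate $P$. At elements $u_i=\prod_az_a^{\xi_{ia}}$, the value of $F$ is unchanged if $\rho(u_i)-1$ is replaced by $\sum_a\xi_{ia}(\rho(z_a)-1)$. By Lemma~\ref{merge}, $F$ is non-zero at a tuple with $O(\log^3D)$ distinct entries. Let $P_0$ be generated by these entries.
\end{proof}

\begin{lemma}\label{radical}
There is an integer $\tau=O(\lambda^4)$, depending only on $n$, with the following property. If $\sigma(H)=\sigma(G)$ and $J(G)^s\ne0$, then $J(K)^s\ne0$ for some $\tau$-factor $K$.
\end{lemma}
\begin{proof}
Put $J=J(G)$ and $E=J/J^2$. We may assume that $s\ge1$ and $J^{s+1}=0$. Then $s<n$, and a product of $s$ elements of $E$ is a well-defined element of $J^s$.

By Wedderburn's principal theorem, $A(H)=\Sigma\oplus J(H)$ for a semisimple subalgebra $\Sigma$. By \eqref{equal}, $A(K)=\Sigma\oplus J(K)$ for every factor $K$. Let $a\mapsto\bar a$ be the projection of $A(G)$ onto $\Sigma$. For $g\in Y$, let $c(g)\in E$ be the image of $g\bar g^{-1}-1$. Then
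\begin{equation}\label{cocycle}
c(gg')=c(g)+\bar g\,c(g')\,\bar g^{-1}.
\end{equation}
For $L\le Y$, let $E[L]$ be the $\Sigma$-bimodule generated by $c(L)$, or equivalently by the images of the elements $g-\bar g$ with $g\in L$. By \eqref{cocycle}, it is enough to let $g$ run over generators of $L$. Note that $E[K_Y]$ is the image of $J(K)$.

Let $i(K)$ be the largest $i\le s$ with $E[K_Y]^iE^{s-i}\ne0$. We need a factor with $i(K)=s$. By Lemma~\ref{escape}, $E$ is the sum of the $E[K'_Y]$, where $K'$ runs over the $1$-factors over $K$. So if $i(K)<s$, one of these factors has $i(K')>i(K)$.

Let $j=O(\lambda^3)$ be the bound of Lemma~\ref{pgroup} for $D\le2n$, and put $\tau=2j\lambda$. We may assume that $m>\tau$. Choose a $j\lambda$-factor $K$ with $i(K)$ maximal. Suppose that $i(K)<s$, and take $K'$ as above, with $i:=i(K')>i(K)$. Let $P$ be a Sylow $p$-subgroup of $K'_Y$. We claim that
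\begin{equation}\label{transfer}
E[K'_Y]=E[H_Y]+E[P].
\end{equation}
Indeed, $c$ induces a $1$-cocycle of $K'_Y$ with values in the quotient of the left side by the right side. It vanishes on $P$, so it is a coboundary $g\mapsto\bar gz\bar g^{-1}-z$. It also vanishes on $H_Y$, so $z$ commutes with $\Sigma$. Thus the cocycle is zero, and \eqref{transfer} follows.

By \eqref{transfer} there is a non-zero product of $s$ elements of $E$ in which each of the first $i$ terms lies in $E[H_Y]$ or has the form $\alpha(g-\bar g)\beta$, with $g\in P$ and $\alpha,\beta\in\Sigma$. Regard a non-zero matrix entry of this product as a function of these elements $g$, and apply Lemma~\ref{pgroup} with $\rho(g)=g\oplus\bar g$. It shows that the elements $g$ can be taken in a subgroup $\langle a_1,\dots,a_j\rangle$ of $P$. Consequently there is a non-zero product
$$\Pi\big(c(a_1),\dots,c(a_j)\big)$$
of $s$ elements of $E$ in which each of the first $i$ terms lies in $E[H_Y]$ or has the form $\alpha\,c(a_l)\beta$. Here $\Pi(e_1,\dots,e_j)$ denotes the result of replacing $c(a_l)$ by $e_l$ in these terms. It is homogeneous in each argument.

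Take elements $y_{lv}$, for $1\le l\le j$ and $1\le v\le\lambda$, as in Lemma~\ref{twist} for $K'$. For $\epsilon_{lv}\in\{0,1\}$, consider the $j\lambda$-factor $K^\epsilon=\langle H,\,y_{lv}a_l^{\epsilon_{lv}}: l,v\rangle$. Let $\theta_1,\dots,\theta_\lambda\in\F$ be linearly independent over $\F_p$. By \eqref{cocycle}, $E[K^\epsilon_Y]$ contains
$$\sum_v\theta_v\,\bar y_{lv}^{-1}\,c(y_{lv}a_l^{\epsilon_{lv}})\,\bar y_{lv}=e_l+\zeta_l\,c(a_l),\qquad\text{where }\ \zeta_l=\sum_v\epsilon_{lv}\theta_v$$
and $e_l$ does not depend on $\epsilon$. Now $\Pi(e_1+\zeta_1c(a_1),\dots,e_j+\zeta_jc(a_j))$ is a polynomial of degree at most $s$ in $\zeta_1,\dots,\zeta_j$. It is non-zero, because its leading coefficient is $\Pi(c(a_1),\dots,c(a_j))$. The $\zeta_l$ range independently over sets of size $2^\lambda>s$. So the polynomial is non-zero for some $\epsilon$. Then $i(K^\epsilon)\ge i>i(K)$, a contradiction.
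\end{proof}

\begin{lemma}\label{plateau}
If $V$ is irreducible and $\sigma(K)=\sigma(H)$ for every $(\tau+1)$-factor $K$, then $H_Y$ is irreducible.
\end{lemma}
\begin{proof}
Choose a $\tau$-factor $K$ and $s\ge0$ with $J(K)^s\ne0$, taking $s$ as large as possible. Let $U$ be a minimal $K_Y$-submodule of $J(K)^sV$. Let $K'$ be a $1$-factor over $K$. Lemma~\ref{radical}, applied inside $K'$, shows that $J(K')^{s+1}=0$. By \eqref{equal}, $J(K')U=0$ and $U$ is $A(K')$-invariant. By Lemma~\ref{escape}, $U$ is $Y$-invariant. So $U=V$, and $\sigma(H)=\sigma(K)=(\dim V)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{span}$]
Fix $n$. Let $\gamma(D)$ be the least $j$ such that, in every system, every irreducible $\F Y$-module of dimension at most $\min(D,n)$ is irreducible for $K_Y$, for some $j$-factor $K$. Thus $\gamma(1)=0$. We bound $\gamma(2D)$ in terms of $\gamma(D)$, using the following claim.

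\smallskip
\emph{If all composition factors of $V$ have dimension at most $D$ and $m\ge\gamma(D)+52\lambda$, then $\sigma(K)=\sigma(G)$ for some $28\lambda$-factor $K$.}
\smallskip

Choose a $26\lambda$-factor $K$ such that $K_Y$ is irreducible on as many composition factors as possible. If one is missed, some $\gamma(D)$-factor $K'$ over $K$ is irreducible on more of them. Apply Lemma~\ref{twist} to $K'$, and apply Lemma~\ref{cosets} to each of these composition factors. Since $n^5(3/4)^{13\lambda}<1$, some $26\lambda$-factor is irreducible on all of them, a contradiction. So none is missed.

Two non-isomorphic composition factors may become isomorphic for $K_Y$. The isomorphism is then unique up to scalars, and its centraliser in $Y$ is proper. There are at most $n^2/2$ such pairs, so $2\lambda$ applications of Lemma~\ref{escape} separate them all. This proves the claim.

Now let $V$ be irreducible of dimension at most $2D$, and put
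$$j=\max\{\gamma(D)+52\lambda,\ 28\lambda+\tau+1\}.$$
We show that $\gamma(2D)\le j+4\lambda$. We may assume that $m>j$. If $K_Y$ has a composition factor of dimension greater than $D$ for some $j$-factor $K$, we apply Lemma~\ref{half} over $K$. Otherwise the claim applies inside every factor defined by exactly $j$ entries. Choose a $28\lambda$-factor $K$ with $\sigma(K)$ maximal. Then no $j$-factor has a larger value of $\sigma$, and Lemma~\ref{plateau}, applied over $K$, shows that $K_Y$ is irreducible. After $\lambda$ doublings we obtain $\gamma(n)\le\tau+O(\lambda^2)=O(\lambda^4)$.

Finally let $V$ be arbitrary. By the claim with $D=n$, some $O(\lambda^4)$-factor $K$ has $\sigma(K)=\sigma(G)$. Write $A(K)=\Sigma\oplus J(K)$ with $\Sigma$ semisimple. Then $\End(V)$ has length $\ell^2$ as a $\Sigma$-bimodule. As long as $A(K)\ne A(G)$, Lemma~\ref{escape} enlarges $A(K)$ at the cost of one entry. This can happen at most $\ell^2$ times.
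\end{proof}

\section{Estimating $\nu(S)$ for a simple group $S$}\label{simple}

\begin{thm}\label{nusimple}
If $S$ is a finite non-abelian simple group, then $\nu(S)=O(\log^4R(S))$.
\end{thm}

We first record some standard consequences of the classification. Let $V=\F^n$, with $\F=\overline{\F}_p$. For a finite irreducible non-abelian simple subgroup $T$ of $\PGL(V)$, let $\tilde T\le\SL(V)$ be the derived group of its preimage in $\GL(V)$. Let $\F_{p^{e(T)}}$ be the field generated by the traces of $\tilde T$. By Wedderburn's theorems, the $\F_p$-span of $\tilde T$ is conjugate to $\Mat_n(\F_{p^{e(T)}})$.

\begin{lemma}\label{facts}
There is a constant $n_0$ such that the following hold for $T$ as above.
\begin{enumerate}[\rm(a)]
\item Suppose that $n\ge n_0$, $R(T)>n/2$ and $T$ is not alternating. Then $T$ is classical in characteristic $p$, and $V$ is its natural module up to an automorphism. In particular $|T|\ge2^{n^2/4}$, and $\End(V)$ has bounded composition length.
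\item $|N_{\PGL(V)}(T):T|\le n^{O(1)}$.
\item For given $n$, $p$ and $e$, the non-alternating groups $T$ with $R(T)>n/2$ and $e(T)=e$ fall into $O(1)$ isomorphism types.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $n_0$ large, $T$ is classical, with a natural module of dimension $n'>n/2$. Its non-trivial representations in other characteristics have degree at least exponential in $n'$ \cite[Theorem 5.3.9]{KL}. In the defining characteristic, the non-trivial irreducible modules other than the twists of the natural one have dimension at least quadratic in $n'$ \cite[Proposition 5.4.11]{KL}. The first assertion follows. The rest is well known for natural modules; see \cite[\S5.4]{KL}.

For (b) and (c), suppose first that $T$ is of Lie type over $\F_{p^f}$. Its rank is at most $n$. Put $e=e(T)$. Since $\F_{p^{6f}}$ is a splitting field \cite[\S5.4]{KL}, we have $e\mid6f$. If $f>6$, Zsigmondy's theorem gives a primitive prime divisor of $p^f-1$. It divides $|T|$ and hence $|\GL_n(p^e)|$, so $f\le ne$. In all cases,
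\begin{equation}\label{ef}
6f/e\ \text{ is a positive integer not exceeding }36n.
\end{equation}

(b) The quotient embeds in the stabiliser of $V$ in $\out(T)$. In the case just considered, the automorphism $\varphi$ induced by the $p$th power map has order at most $3f$ and generates a subgroup of index $O(n)$ in $\out(T)$. A power $\varphi^i$ stabilises $V$ only if $e\mid i$. So (b) follows from \eqref{ef}. For the other simple groups, $|\out(T)|\le n^{O(1)}$ by \cite[Theorem 5.3.9]{KL}.

(c) For $n\ge n_0$ this follows from (a), since the trace field of the natural module is the field over which that module is defined. For $n<n_0$, all but boundedly many of the groups $T$ are of Lie type in characteristic $p$ \cite[\S5.3]{KL}, and we use \eqref{ef}.
\end{proof}

Primitive linear groups are understood to be irreducible.

\begin{lemma}\label{primitive}
There is $\beta=O(\log^2n)$, depending only on $n\ge2$, with the following property. Every finite primitive subgroup $M$ of $\PGL(V)$ has a normal subgroup $M^*=T_1\times\dots\times T_u$ of index at most $2^\beta$, where $u\ge0$, each $T_i$ is non-abelian simple with an irreducible projective representation of degree $n_i\ge2$, and $n_1\cdots n_u$ divides $n$. If some $n_i>n/2$, then $M^*$ is simple and irreducible.
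\end{lemma}
\begin{proof}
Let $\tilde M$ be the preimage of $M$ in $\SL(V)$, let $Z$ be its group of scalars and let $F$ be its Fitting subgroup. Let $M^*$ be the image of the product of its components. By Clifford's theorem this product acts homogeneously. Its irreducible constituent is a tensor product of modules for the components, and the $n_i$ are their dimensions. In particular $u\le\log n$, and the last assertion holds.

Abelian normal subgroups of $\tilde M$ are scalar. By P.~Hall's theorem on groups of symplectic type, $F$ is a central product of $Z$ and extraspecial groups, so $|F:Z|\le n^2$. Thus $|F|\le n^3$ and $\log|\aut F|\le9\log^2n$. The generalised Fitting subgroup has centraliser $Z$, so Lemma~\ref{facts}(b) gives $|M:M^*|\le|\aut F|\cdot u!\cdot\prod_in_i^{O(1)}$.
\end{proof}

Call a finite primitive subgroup $M$ of $\PGL(V)$ \emph{large} if $M^*$ is simple, $R(M^*)>n/2$ and $|M^*|>2^\beta(n+6)!$. Then $M^*$ is irreducible. It is not alternating, because $R(\alt(c))\ge c-2$ for $c\ge9$ \cite[Proposition 5.3.7]{KL}.

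Every finite overgroup $M_1$ of a large group $M$ is large, and $M^*\le M_1^*$. Indeed, $M^*$ is simple of order greater than $2^\beta$, so it lies in $M_1^*$. It then embeds in a simple factor $T$ of $M_1^*$, and $R(T)>n/2$ forces $M_1^*=T$.

The next lemma removes the dependence on the field. It plays the part of the subfield argument in \cite{AG}.

\begin{lemma}\label{large}
Let $\pi:Y\to\PGL(V)$ be a homomorphism with $\pi(H_Y)$ large. Then $\pi(K_Y)=\pi(Y)$ for some $O(\log^2n)$-factor $K$.
\end{lemma}
\begin{proof}
Put $T_0=\pi(H_Y)^*$. Choose a basis in which the $\F_p$-span of $\tilde T_0$ is $\Mat_n(\F_{p^{e(T_0)}})$. Let $\pi(H_Y)\le M\le\pi(Y)$ and $T=M^*$. The $\F_p$-span of $\tilde T$ contains $\Mat_n(\F_p)$, so it equals $\Mat_n(\F_{p^{e(T)}})$. It is normalised by $M$, so $M\le\PGL_n(p^{e(T)})$ by the Skolem--Noether theorem. Conversely, if $T\le\PGL_n(p^e)$, then $\tilde T\le\SL_n(p^e)$ and $e(T)\mid e$.

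We apply Lemma~\ref{divisor} with $e_0=e(\pi(Y)^*)$ and $Y_e=\pi^{-1}(\PGL_n(p^e))$. If $M=\pi(K_Y)$, then $e(K)=e(T)$ by the above. Each index in the hypothesis of that lemma is at least the smallest index $a$ of a proper subgroup of $T$. Moreover $e(T)n^2\le|\tilde T|\le n|T|$. So the number of primes dividing $e(T)$ is at most $\log|T|\le\log a!<a^2$, and the hypothesis holds. We obtain a $4$-factor $K$ with $e(K)=e_0$.

Now enlarge $\pi(K_Y)$ one entry at a time, using Lemma~\ref{escape}. For the groups $M$ in the resulting chain, the subgroups $M^*$ are nested and satisfy $e(M^*)=e_0$. By Lemma~\ref{facts}(c) only $O(1)$ of them are distinct. Each accounts for at most $\beta+1$ terms of the chain.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{nusimple}$]
Put $n=R(S)$ and $z=\log n\ge1$. We prove that $\nu(S)\le Cz^4$ by induction on $n$. The implied constants below do not depend on $C$. By Lemma~\ref{nu}(d) we may assume that $S$ is not alternating. Embed $S$ in $\PGL(V)$ with $\dim V=n$. By the minimality of $n$, the group $S$ is irreducible and does not embed in $\perm(n)$, so it is primitive. Let $\pi:Y\to S$ be an epimorphism.

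By Lemma~\ref{facts}(a), the module $\End(V)$ has bounded length. By Theorem~\ref{span} there is a $j_0$-factor $K$, with $j_0=O(z^4)$, such that $\pi(K_Y)$ and $S$ have the same invariant subspaces in $\End(V)$. A group fixes a subspace $U$ of $V$ if and only if it fixes $\mathrm{Hom}(V,U)$. It permutes the summands of a decomposition of $V$ if and only if it fixes the span of the corresponding projections. Hence $\pi(K_Y)$ is primitive.

Let $M\le S$ be primitive and not large, with $M^*=T_1\times\dots\times T_u$. By Lemma~\ref{nu}, $\nu(M)\le\beta+\sum_i\nu(T_i)$. If $R(T_i)\le n/2$ for all $i$, then induction gives
$$\sum_i\nu(T_i)\le C(z-1)^3\sum_i\log n_i\le C(z^4-z^3).$$
Otherwise $u=1$ and $|T_1|\le2^\beta(n+6)!$. By Lemma~\ref{facts}(a), $T_1$ is then alternating or of bounded order, so $\nu(T_1)=O(z)$. Thus there is an integer $b\le C(z^4-z^3)+O(z^2)$ such that $\nu(M)\le b$ for all such $M$.

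Put $j=\max(j_0,b+1)$. Among the $j$-factors $K$ with $M=\pi(K_Y)$ primitive, choose one with $|M|$ maximal. Suppose that $M$ is proper and not large. The definition of $\nu(M)$, applied inside $K$, gives a $b$-factor with image $M$. Lemma~\ref{escape} then gives a $j$-factor with a larger image, a contradiction. So $M=S$ or $M$ is large. By Lemma~\ref{large}, applied over $K$,
$$\nu(S)\le\max\{O(z^4),\ C(z^4-z^3)\}+O(z^2).$$
This is at most $Cz^4$ when $C$ is large enough.
\end{proof}

For a non-abelian simple group $T$, every subgroup of $\out(T)$ has a subnormal series with at most five factors, all cyclic \cite[Chapters 2 and 5]{KL}. Lemma~\ref{nu} and Theorem~\ref{nusimple} therefore give the following.

\begin{cor}\label{socle}
If $T^u\le M\le\aut(T)\,\mathrm{wr}\,\perm(u)$, then $\nu(M)=O(u\log^4R(T)+u\log u)$.
\end{cor}

\section{A result on non-abelian minimal normal subgroups}\label{sylow}

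Let $N=S_1\times\dots\times S_t\cong S^t$ be a non-abelian minimal normal subgroup of a finite group $G$. Fix a chain
$$G=Y_0>Y_1>\dots>Y_{h-1}=N_G(S_1)>Y_h=C_G(S_1)$$
in which $Y_i$ is maximal in $Y_{i-1}$ for $i<h$. Let $M_i$ be the group induced by $Y_{i-1}$ on the cosets of $Y_i$. Thus $M_1,\dots,M_{h-1}$ are primitive permutation groups whose degrees have product $t$, and $M_h$ is almost simple with socle $S$. Put
$$\kappa=\sum_{i=1}^h\nu(M_i).$$

\begin{thm}\label{kappa}
We have $\kappa=O(\log^4(t\,R(S)))$. If $d\ge2$ and $d_p(G)\le d$ for every prime $p$, then also $\kappa=O(\log^5d)$.
\end{thm}

For a permutation group $M$ and a prime $l$, let $o_l(M)$ be the number of orbits of a Sylow $l$-subgroup. We write $o_l(G)$ for the action on $\{S_1,\dots,S_t\}$. Counting these orbits, and playing two primes against each other on blocks of imprimitivity, are ideas from \cite[Section 3]{LMS}.

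\begin{lemma}\label{orbits}
Suppose that $d_p(G)\le d$ for every prime $p$. Then $o_l(G)\le d$ for every prime $l$ dividing $|S|$, and $R(T)=O(d^2)$ for every non-abelian simple section $T$ of $G$.
\end{lemma}
\begin{proof}
Let $Q$ be a Sylow $l$-subgroup of $\aut(S)$, put $Q_0=Q\cap S$, and write $|Q_0\frat(Q):\frat(Q)|=l^e$. Tate's theorem \cite[p.~431]{Hu} says that $Q_0\le\frat(Q)$ would force $S$ to have a normal $l$-complement. So $e\ge1$. Also $e\ge d(Q)-d(Q/Q_0)\ge d(Q)-5$.

Embed $G/C_G(N)$ in $\aut(S)\,\mathrm{wr}\,\perm(t)$. Let $P$ be a Sylow $l$-subgroup of $G/C_G(N)$, with image $\bar P$ in $\perm(t)$. After conjugation, $Q_0^t\le P\le Q\,\mathrm{wr}\,\bar P$. Multiplying the coordinates along each orbit of $\bar P$ defines a homomorphism from $Q\,\mathrm{wr}\,\bar P$ to $(Q/\frat(Q))^{o_l(G)}$. The image of $P$ has rank at least $e\cdot o_l(G)$. Hence $o_l(G)\le d$ and $d(Q)\le d+5$.

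If $S=\alt(n)$, choose $l$ with $\sqrt n<l\le2\sqrt n$. Then $d(Q)=\lfloor n/l\rfloor$. If $S$ is of Lie type of untwisted rank $r>8$, let $l$ be its characteristic. Then $Q=Q_0\rtimes\Phi$, where $\Phi$ consists of field and graph automorphisms and their products. The symmetries of the Dynkin diagram have at least $r/2$ orbits on its nodes. The group $Q_0$ maps $\Phi$-equivariantly onto the direct product of the maximal unipotent subgroups of the corresponding Levi factors. Each of these has a quotient of order $l$ centralised by $\Phi$, so $d(Q)\ge r/2$. For all other $S$, $R(S)$ is bounded. Thus $R(S)=O(d^2)$.

Passing to quotients of $G$, we get the same bound for every non-abelian composition factor. Finally, a non-abelian simple section $T$ of a finite subgroup of $\PGL_n(\overline{\F}_p)$ has $R(T)\le n$, by the theorem of Feit and Tits \cite{FT} (see \cite[\S5.3]{KL}).
\end{proof}

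We use the O'Nan--Scott theorem \cite[Chapter 4]{DM} in the following form. A primitive group $M$ with non-abelian socle $T^u$ lies in $M_0\,\mathrm{wr}\,\perm(s)$, in product action on $\Delta^s$ with $s\ge1$. Here $M_0$ has socle $T^v$, we have $u\le sv$, and either $v=1$ or $|\Delta|=|T|^{v-1}$.

\begin{lemma}\label{few}
Let $M$ be a primitive permutation group of degree $n\ge2$, let $p\in\{3,5\}$, and put $z=o_2(M)o_p(M)$. Then $z\ge2$. If $M$ is affine, then $\log n=O(\log z)$. If $M$ has non-abelian socle $T^u$, then $u=O(\log z)$.
\end{lemma}
\begin{proof}
We have $z\ge2$, because $n$ cannot be a power of both $2$ and $p$.

For any prime $l$, an $l$-subgroup of $\perm(s)$ has at least $(4/3)^{\lfloor s/2\rfloor}$ orbits on subsets. For $l$ odd, this holds because its order is at most $3^{s/2}$. For $l=2$, the group preserves a set of $\lfloor s/2\rfloor$ disjoint pairs and induces a group of order at most $2^{\lfloor s/2\rfloor}$ on them, while there are $3^{\lfloor s/2\rfloor}$ patterns of intersection sizes with these pairs.

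Let $M$ be affine, with $n=q^a$ and $q$ prime. Let $l\in\{2,p\}\setminus\{q\}$ and let $L$ be a Sylow $l$-subgroup of $\GL_a(q)$. Then $L$ has at most $z$ orbits on vectors. Let $e\in\{1,2,4\}$ be the order of $q$ modulo $l$, or modulo $4$ if $l=2$. By \cite{We,CF}, $L$ permutes $\lfloor a/e\rfloor$ independent subspaces of dimension $e$, and $|L|\le(c\,b^{1/e})^a$. Here $c$ is an absolute constant, and $b$ is the $l$-part of $q-1$, $q+1$ or $q^2+1$, according as $e=1$, $2$ or $4$.

Considering the supports of vectors in the sum of these subspaces, we obtain $a=O(\log z)$. This suffices if $q\le5$. If $q>5$, then $b^{1/e}\le2\sqrt q$ for at least one of the two choices of $l$. For that choice $z\ge(\sqrt q/(2c))^a$, and so $n\le z^2(2c)^{2a}\le z^{O(1)}$.

Now let $M\le M_0\,\mathrm{wr}\,\perm(s)$ be as above. Choose $l\in\{2,p\}$ such that $|\Delta|$ is not a power of $l$. A Sylow $l$-subgroup of $M_0$ fixes a non-empty proper subset of $\Delta$. Recording which coordinates lie in this subset, we obtain $s=O(\log z)$. This suffices if $v<16$. Suppose that $v\ge16$. We have $|\out(T)|<|T|$ and $|T|_2<|T|^{1/2}$ \cite{KLST}, so $|M_0|_2\le(2|T|_2)^v|T|\le|T|^{3v/4+1}$, as $M_0\le T^v.(\out(T)\times\perm(v))$. Hence
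$$z\ge\Big(\frac{|\Delta|}{2|M_0|_2}\Big)^s\ge\Big(\frac{|T|^{v/4-2}}{2}\Big)^s\ge2^{sv/2}\ge2^{u/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{kappa}$]
By Corollary~\ref{socle}, $\nu(M_h)=O(\log^4R(S))$. Let $i<h$ and let $n_i$ be the degree of $M_i$. If $M_i$ is affine, then $\nu(M_i)\le\log|M_i|\le2\log^2n_i$. If $M_i$ has non-abelian socle $T^u$, then $n_i\ge R(T)^{u/2}$ by the O'Nan--Scott theorem, so Corollary~\ref{socle} gives $\nu(M_i)=O(\log^4n_i)$. The first assertion follows, since $\prod_in_i=t$.

For the second, choose $p\in\{3,5\}$ dividing $|S|$. This is possible, since the non-abelian simple groups of order prime to $3$ are the Suzuki groups. Let $P$ be a Sylow $l$-subgroup of $G$. The stabiliser in $P$ of a coset of $Y_{i-1}$ acts on the cosets of $Y_i$ inside it as an $l$-subgroup of $M_i$. So at least $o_l(M_i)$ orbits of $P$ on the cosets of $Y_i$ lie above each orbit on the cosets of $Y_{i-1}$. Hence $\prod_{i<h}o_l(M_i)\le o_l(G)$. Putting $z_i=o_2(M_i)o_p(M_i)$, we deduce from Lemma~\ref{orbits} that
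$$\sum_{i<h}\log z_i\le2\log d.$$
By Lemmas~\ref{orbits} and~\ref{few} and Corollary~\ref{socle}, $\nu(M_i)=O(\log z_i\cdot\log^4d)$ for $i<h$, and $\nu(M_h)=O(\log^4d)$. Summing gives $\kappa=O(\log^5d)$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{chief} and Corollary \ref{coro}}\label{proofs}

In the next two lemmas we keep the notation of Section~\ref{sylow}.

\begin{lemma}\label{diagonal}
Let $K\le G$ be transitive on $\{S_1,\dots,S_t\}$, and suppose that $D=K\cap N$ projects onto every $S_i$. Let $D'$ be a $K$-invariant subgroup with $D\le D'\le N$, and let $y\in G$. Then $|\langle K,yw\rangle\cap N|\ge|D'|$ for some $w\in D'$.
\end{lemma}
\begin{proof}
A subdirect product of non-abelian simple groups is a direct product of full diagonal subgroups. So we can identify $N$ with the group of functions $\{1,\dots,t\}\to S$ in such a way that $D$ consists of the functions constant on the parts of some partition. The $K$-invariant subgroups between $D$ and $N$ correspond in the same way to the $K$-invariant refinements of this partition. Let $\mathcal P'$ correspond to $D'$, and put $s=|\mathcal P'|$. For $v\in N$, let $\mathcal P(v)$ correspond to $\langle D,v^K\rangle$.

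Choose $v\in D^y$ with no trivial coordinate. Since $v^w\in\langle K,yw\rangle$, it suffices to find $w\in D'$ with $|\mathcal P(v^w)|\ge s$. We may assume that $|\mathcal P(v)|<s$. Then $s\ge2$, and the common refinement $\mathcal R$ of $\mathcal P(v)$ and $\mathcal P'$ has fewer than $s^2$ parts. It refines every $\mathcal P(v^w)$.

Fix a set of representatives for the parts of $\mathcal R$. Suppose that $\mathcal P(v^w)$ does not refine $\mathcal P'$. By transitivity there is a representative $j$ that lies in the same part of $\mathcal P(v^w)$ as $1$, but in a different part of $\mathcal P'$. Then
\begin{equation}\label{edges}
v^w(1^g)=v^w(j^g)\qquad\text{for every }g\in K.
\end{equation}
For a fixed $j$, form the graph on $\mathcal P'$ that joins the parts containing $1^g$ and $j^g$, for each $g\in K$. It has no loops and no isolated vertices, so it contains a forest with at least $s/2$ edges.

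Let $w\in D'$ be uniform. Its values on the parts of $\mathcal P'$ are independent, and we reveal them along the trees of the forest. A non-trivial conjugacy class of $S$ has at least five elements. So the equation of each edge holds with conditional probability at most $1/5$, and \eqref{edges} holds with probability at most $5^{-s/2}$. Since $s^25^{-s/2}<1$, some $\mathcal P(v^w)$ refines $\mathcal P'$.
\end{proof}

The following lemma is the reason why a single extra generator is enough.

\begin{lemma}\label{lift}
Let $1\ne x\in N$ and $m\ge3\kappa+5$. Let $\mathbf a,\mathbf g\in G^m$ be congruent modulo $N$, with $\langle x,\mathbf a\rangle=\langle x,\mathbf g\rangle=G$. Then $\mathbf a$ can be transformed into $\mathbf g$ by $\langle x\rangle$-moves.
\end{lemma}
\begin{proof}
Call a subgroup $K$ \emph{full} if $x\in K$ and $K\cap Y_{i-1}$ induces $M_i$ for every $i$. In that case induction on $i$ gives $G=KY_i$, and so $G=KC_G(S_1)$. Thus $K$ is transitive on the $S_i$, and $N_K(S_1)$ induces all inner automorphisms of $S_1$. The projection of $K\cap N$ to $S_1$ is therefore normal in $S_1$. It is non-trivial because $x\in K$. Hence a full subgroup satisfies the hypotheses of Lemma~\ref{diagonal}.

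Put $c=\kappa+2$. We claim that every system $(G,H,\mathbf x)$ with $x\in H$ has a full $c$-factor containing $N$. Apply the definition of $\nu(M_i)$ with $Y=Y_{i-1}$, for $i=1,\dots,h$ in turn, each time over the factor already obtained. This gives a full $\kappa$-factor $K$. We may assume that at least three entries remain.

Choose a $1$-factor $K_1$ over $K$ with $|K_1\cap N|$ maximal. Suppose that $K_1\cap N\ne N$. Then $K_1\cap N$ is not normal in $G$, so one of the remaining entries fails to normalise it. Adding that entry gives a $2$-factor $K_2$ over $K$ with $K_2\cap N>K_1\cap N$. Apply Lemma~\ref{diagonal}, with $D'=K_2\cap N$ and with $y$ a third entry. The $1$-factor $\langle K,yw\rangle$ over $K$ contradicts the choice of $K_1$. This proves the claim.

A move is specified by words in $x$ and the entries. If we apply the same words to $\mathbf a$ and to $\mathbf g$, the two tuples stay congruent modulo $N$. Using the claim and such simultaneous moves, we arrange that $\langle x,a_1,\dots,a_c\rangle$ is full and contains $N$. Using the claim again, with $H=\langle x,g_1,\dots,g_c\rangle$, we arrange that $\langle x,g_1,\dots,g_{2c}\rangle$ contains $N$, without changing the first $c$ entries. Then
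$$K:=\langle x,a_1,\dots,a_{2c}\rangle=\langle x,g_1,\dots,g_{2c}\rangle$$
is full and contains $N$. So we can make $a_i=g_i$ for all $i>2c$. We can also multiply these common entries by arbitrary elements of $K$, in both tuples at once.

Since $K$ is full, any common entry can be turned into an element of $Y_{i-1}$ with a prescribed image in $M_i$. As $\sum_id(M_i)\le\kappa$, we can arrange that $\langle x,a_{2c+1},\dots,a_{2c+\kappa}\rangle$ is full. Since $2c+\kappa+1=3\kappa+5\le m$, one more common entry is available. By Lemma~\ref{diagonal} with $D'=N$, after multiplying it by an element of $N$ we have
$$N\le\langle x,a_{2c+1},\dots,a_{2c+\kappa+1}\rangle.$$
Now we can replace $a_i$ by $g_i$ for every $i\le2c$. The two tuples then coincide.
\end{proof}

\begin{proof}[Proofs of Theorems~$\ref{main}$ and~$\ref{chief}$]
We show by induction on $|G|$ that all generating $k$-tuples are Nielsen equivalent. The hypotheses of both theorems pass to quotients. Let $G\ne1$, let $N$ be a minimal normal subgroup, and fix a generating $(k-1)$-tuple $\mathbf g$ of $G$.

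By induction, any generating $k$-tuple is equivalent to a tuple $(\mathbf a,x)$ with $\mathbf a\equiv\mathbf g\pmod N$ and $x\in N$. If $x=1$, then $\mathbf a$ generates $G$ and we can replace $x$ by any element. So we may assume that $x\ne1$. It suffices to reach a tuple $(\mathbf g,x')$, since this is equivalent to $(\mathbf g,1)$.

If $N$ is abelian, we follow Dunwoody \cite{Du}. Any tuple congruent to $\mathbf g$ generates a subgroup that induces the same automorphisms on $N$ as $G$ does. So we can repeatedly replace the last entry by any conjugate of $x$ and multiply any $a_i$ by it. The conjugates of $x$ generate $N$, so we reach $(\mathbf g,x')$.

If $N$ is non-abelian, Theorem~\ref{kappa} gives $k-1\ge3\kappa+5$, provided that $C$ is large enough. Then Lemma~\ref{lift} takes $(\mathbf a,x)$ to $(\mathbf g,x)$.

Finally, $(\mathbf g,1)$ is not independent, which gives the bound on $\mu(G)$.
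\end{proof}

\begin{proof}[Proof of Corollary~$\ref{coro}$]
Choose $d_0\ge2$ such that $C(\log d)^5\le d+1$ for all $d\ge d_0$. By \cite{Gu,Lu} we have $d(G)\le d+1$. Now apply Theorem~\ref{main}.
\end{proof}

\end{document}
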